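\documentclass[11pt]{article}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}[theorem]{Question}

\newcommand{\ex}{\operatorname{ex}}
\newcommand{\Cor}{\operatorname{Cor}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\eps}{\varepsilon}
\newcommand{\emp}{\varnothing}
\newcommand{\bA}{\mathbf A}
\newcommand{\bw}{\mathbf w}
\newcommand{\bx}{\mathbf x}

\title{Irrational Exponents in Graphs with a Forbidden Cycle}
\author{Claude}
\date{Autonomous unpublished manuscript}

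\begin{document}
\maketitle

\begin{abstract}
Let $\ex(n,T,C_\ell)$ be the maximum number of copies of a graph $T$ in an $n$-vertex graph with no cycle of length $\ell$. We prove that, for every $\ell\ge4$ and every real algebraic number $\xi$, there are a connected graph $T$ and an integer $r$ such that $\ex(n,T,C_\ell)=n^{r+\xi+o(1)}$. Thus generalized Tur\'an numbers can have irrational exponents, already in $C_4$-free graphs, whereas the exponents under a circumference restriction are always integers. We also prove that transcendental exponents occur, and that no algorithm decides from $T$ whether the exponent is an integer. The same statements hold for the ordinary Tur\'an numbers of finite families of uniform hypergraphs.
\end{abstract}

\section{Introduction}\label{sec:intro}

Given graphs $T$ and $G$, we write $N(T,G)$ for the number of subgraphs of $G$ isomorphic to $T$. The generalized Tur\'an number, whose systematic study began with Alon and Shikhelman~\cite{AS}, is
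\[
\ex(n,T,\cF)=\max\{N(T,G): |V(G)|=n\text{ and $G$ contains no member of }\cF\}.
\]
We write $\ex(n,T,F)$ when $\cF=\{F\}$. A function of $n$ has \emph{exponent} $\alpha$ if it equals $n^{\alpha+o(1)}$.

The problem is well understood when all long cycles are forbidden. Erd\H{o}s and Gallai~\cite{EG} bounded the number of edges, and Luo~\cite{Luo} bounded the number of cliques. Zhu, Gy\H{o}ri, He, Lv, Salia and Xiao~\cite{Zhu} counted $C_4$ and $C_5$ and conjectured the answer for longer cycles. Zhao and Wang~\cite{ZW} proved their conjecture, which gives the exact maximum number of copies of $C_q$ in large graphs of circumference at most $L$ for all $L>q\ge4$. For an arbitrary graph $T$, Liu's theorem on sparse classes~\cite{Liu} shows that the maximum under a circumference restriction is zero or $\Theta(n^r)$ for an integer $r$. Letzter~\cite{Letzter} proved the same when a tree is forbidden.

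The next step is to forbid only one cycle. Gishboliner and Shapira~\cite{GS} determined the order of $\ex(n,C_q,C_\ell)$ for $q\ge4$, and Gerbner, Gy\H{o}ri, Methuku and Vizer~\cite{GGMV} independently did so for two even lengths. For even $q<\ell$ with $\ell$ even, Liu and Wu~\cite{LW} found the asymptotic value, and Han and Chen~\cite{HC} found the exact value. Cui, Gy\H{o}ri, Zhang and Zhu~\cite{CGZZ} recently determined $\ex(n,C_3,C_5)$ asymptotically. All exponents in these results are integers or halves of integers.

This agrees with a general expectation. Erd\H{o}s~\cite{Erdos} conjectured that the Tur\'an number of every bipartite graph has a rational exponent. In the converse direction, Frankl~\cite{Frankl} realized all rational exponents $\alpha\ge1$ by finite families of hypergraphs, and Bukh and Conlon~\cite{BC} realized all rationals between $1$ and $2$ by finite families of graphs. English, Halfpap and Krueger~\cite{EHK} and English and Spiro~\cite{ES} proved analogous results for generalized Tur\'an numbers. We are not aware of any earlier irrational exponent in these settings. It is therefore natural to ask how far the results on cycles extend to other counted graphs.

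\begin{question}\label{q:main}
Fix $\ell$. Is the exponent of $\ex(n,T,C_\ell)$ always rational? Can it be determined from $T$?
\end{question}

For $\ell=3$ both answers are positive, since a blow-up of a triangle-free graph is triangle-free. We show that both answers are negative for every other cycle. Our main result is the following.

\begin{theorem}\label{thm:main}
Fix an integer $\ell\ge4$.
\begin{enumerate}[label=(\roman*),leftmargin=2.4em]
\item For every real algebraic number $\xi$, there are a connected graph $T$ and an integer $r$ such that
\[
\ex(n,T,C_\ell)=n^{r+\xi+o(1)}.
\]
\item There is a connected graph $T$ for which $\ex(n,T,C_\ell)$ has a transcendental exponent.
\end{enumerate}
If $\ell=4$, then $T$ can be chosen to be bipartite in both parts.
\end{theorem}

\begin{theorem}\label{thm:undecidable}
Fix an integer $\ell\ge4$. There is no algorithm which, given a connected graph $T$, decides whether $\ex(n,T,C_\ell)=n^{r+o(1)}$ for some integer $r$.
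\end{theorem}

The graphs $T$ are large, and these theorems say nothing about $T=K_2$, which is the case in Erd\H{o}s's conjecture. The method does apply to edges in hypergraphs. For a family $\cF$ of $k$-uniform hypergraphs, let $\ex_k(n,\cF)$ be its ordinary Tur\'an number.

\begin{theorem}\label{thm:hyper}
For every real algebraic number $\xi$, there are integers $k,r$ and a finite family $\cF$ of $k$-uniform hypergraphs such that $\ex_k(n,\cF)=n^{r+\xi+o(1)}$. Transcendental exponents also occur, and it is undecidable, given $k$ and a finite family $\cF$, whether $\ex_k(n,\cF)$ has an integer exponent.
\end{theorem}

\subsection{Proof sketch and organization}

The source of the irrationality is elementary. If a bounded sequence satisfies $3w(i+1)\le w(i)+w(i+2)$ for all $i\ge0$, then
\[
w(1)\le\frac{3-\sqrt5}{2}\,w(0),
\]
with equality for a geometric sequence. The main difficulty is to make one finite graph enforce infinitely many such inequalities, with an error small enough to give the exact optimum.

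We use three reductions. First, in a $C_\ell$-free graph, the images of some vertices of a suitable graph $T$ determine the images of others. We design $T$ so that its copies solve a prescribed network of such dependencies. Second, we show that the supremum of any rational linear combination of entropies, subject to dependencies, is the exponent of a network up to an integer. Third, we encode an infinite linear program by finitely many random variables. Repeated resampling produces the infinitely many unknowns of the program, and explicit linear maps over $\mathbb F_2$ attain the resulting bound asymptotically.

Several ideas come from information theory. Gottlob, Lee, Valiant and Valiant~\cite{GLVV} and Gogacz and Toru\'nczyk~\cite{GT} related counting under functional dependencies to entropy. The passage from entropy to type classes follows Chan and Yeung~\cite{CY}. The resampling step is the copy construction of Zhang and Yeung~\cite{ZY}, which Mat\'u\v{s}~\cite{Matus} iterated to obtain infinitely many information inequalities. Li~\cite{Li}, K\"uhne and Yashfe~\cite{KY} and Yashfe~\cite{Yashfe} proved undecidability results for entropy functions, which are related to Theorem~\ref{thm:undecidable} but are not used here. Our weighted dimension counts are in the spirit of the irrational $\ell^2$-Betti numbers of Austin~\cite{Austin} and Grabowski~\cite{Grabowski}. The encoding of Post's problem by matrices goes back to Paz~\cite{Paz}.

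Section~\ref{sec:prelim} defines networks and states the classical results that we need. The three reductions are proved in Sections~\ref{sec:graphs}, \ref{sec:entropy} and~\ref{sec:programs}. In Section~\ref{sec:completion} we choose the programs and prove Theorems~\ref{thm:main} and~\ref{thm:undecidable}. Section~\ref{sec:hyper} deduces Theorem~\ref{thm:hyper}.

\section{Preliminaries and notation}\label{sec:prelim}

We work with finite simple graphs, and write $v(T)=|V(T)|$ and $[n]=\{1,\ldots,n\}$. For a finite alphabet $\Sigma$, let $\Sigma^*$ be the set of finite words. The empty word is $\emp$, and $|\sigma|$ is the length of $\sigma$. Logarithms have base two.

\subsection{Entropy}

All random variables have finite range. The symbols $H$ and $I$ denote entropy and mutual information. The total correlation of $Y_1,\ldots,Y_k$ given $\theta$ is
\[
\Cor(Y_1,\ldots,Y_k\mid\theta)=\sum_{i=1}^kH(Y_i\mid\theta)-H(Y_1,\ldots,Y_k\mid\theta)\ge0.
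\]
We omit $\theta$ when it is constant.

\begin{lemma}\label{lem:cor}
If $Y_i'$ is a function of $(Y_i,\theta)$ for every $i$, then
\[
\Cor(Y_1',\ldots,Y_k'\mid\theta)\le\Cor(Y_1,\ldots,Y_k)+I(Y_1,\ldots,Y_k;\theta).
\]
\end{lemma}

\begin{proof}
We have $\Cor(Y_1,\ldots,Y_k\mid\theta)=\sum_iI(Y_i;Y_1,\ldots,Y_{i-1}\mid\theta)$. By data processing, this does not increase when each $Y_i$ is replaced by $Y_i'$. Now use $H(Y_i\mid\theta)\le H(Y_i)$ in the definition.
\end{proof}

\subsection{Networks}

A \emph{network} $\cN$ consists of a finite set $U$ of variables and a finite set of rules. A rule is a \emph{projection} $x\to z$ or a \emph{pairing} $z=(x,y)$, where the variables in a rule are distinct. The network is \emph{connected} if the rules, viewed as subsets of $U$, form a connected hypergraph on $U$.

In a set of vectors indexed by $U$, some coordinates \emph{determine} another if any two vectors that agree in the former also agree in the latter. An \emph{$n$-code} for $\cN$ is a set of such vectors with the following properties.
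\begin{enumerate}[label=(\roman*),leftmargin=2.4em]
\item Every coordinate takes at most $n$ values.
\item For every projection $x\to z$, the coordinate $x$ determines $z$.
\item For every pairing $z=(x,y)$, the coordinate $z$ determines $x$ and $y$, and these two together determine $z$.
\end{enumerate}
Let $c(n,\cN)$ be the largest size of an $n$-code. If $c(n,\cN)=n^{\gamma+o(1)}$, then $\gamma$ is the \emph{capacity} of $\cN$.

\subsection{Three classical results}

\begin{lemma}[Pisot, see Salem~\cite{Salem}]\label{lem:pisot}
For every real algebraic number $\xi$, there is a real algebraic integer $\beta>1$ such that $\Q(\beta)=\Q(\xi)$ and all other conjugates of $\beta$ have modulus less than $1$.
\end{lemma}

\begin{lemma}[Roth~\cite{Roth}]\label{lem:roth}
For every real algebraic number $\eta$, there is $c>0$ such that $|\eta-p/q|\ge cq^{-5/2}$ for all integers $p$ and $q\ge1$ with $p/q\ne\eta$.
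\end{lemma}

\begin{lemma}[Post~\cite{Post}]\label{lem:post}
There is no algorithm which, given a finite alphabet $\Sigma$ and words $u_g,v_g\in\{1,2\}^*$ for $g\in\Sigma$, decides whether some nonempty word $g_1\cdots g_k$ satisfies $u_{g_1}\cdots u_{g_k}=v_{g_1}\cdots v_{g_k}$.
\end{lemma}

\section{From networks to graphs}\label{sec:graphs}

This section shows that one forbidden cycle can enforce all rules of a network.

\begin{theorem}\label{thm:graph}
Let $\ell\ge4$, and let $\cN$ be a connected network of capacity $\gamma$. One can construct from $\cN$ a connected graph $T$ and an integer $f$ such that $\ex(n,T,C_\ell)=n^{f+\gamma+o(1)}$. If $\ell=4$, then $T$ can be chosen to be bipartite.
\end{theorem}

Throughout the section, put $m=\lfloor\ell/2\rfloor$ and $s=\lfloor\ell/4\rfloor$. Thus
\begin{equation}\label{eq:ms}
s\ge1,\qquad 2s\le m,\qquad 8s>\ell.
\end{equation}

\subsection{The counted graph}

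For each pairing $z=(x,y)$, add the projections $z\to x$ and $z\to y$. This does not change the codes. Associate with each projection $x\to z$ the triple $(x,x,z)$, whose \emph{top} is $x$. Associate with each pairing $z=(x,y)$ the triple $(x,y,z)$, whose \emph{top} is $z$. The rules hold exactly when the first two entries of every triple determine the third. In a code, the top determines all entries of its triple.

We first build a \emph{skeleton} $T_0$, some of whose vertices are labelled by variables.
\begin{enumerate}[label=(\alph*),leftmargin=2.4em]
\item Take one vertex for each variable. For each triple, add a \emph{centre} and join it to the three entries by internally disjoint paths of length $\ell$, called \emph{arms}.
\item The \emph{port} of an arm is its vertex at distance $s$ from the centre. The centre and the arm vertices before the ports are \emph{inner}, and they are labelled by the top of the triple. All other vertices defined so far are \emph{outer}. Label each variable by itself, and each outer vertex of an arm by the variable at the end of that arm.
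\item Attach to every outer vertex a path of length $m-s$, called its \emph{leg}. The far end of the leg is a \emph{hub}. The internal vertices of the leg receive the label of the outer vertex.
\item Attach two leaves to every hub.
\end{enumerate}
The graph $T_0$ is connected and has no cycle shorter than $2\ell$. Let $f$ be the number of leaves added in~(d). Obtain $T$ from $T_0$ by extending every edge to a copy of $K_{\ell-1}$, using $\ell-3$ new vertices for each edge.

\subsection{The upper bound}

\begin{lemma}\label{lem:upper}
We have $\ex(n,T,C_\ell)\le v(T)^{v(T)}n^fc(n,\cN)$.
\end{lemma}

\begin{proof}
Let $G$ be an $n$-vertex $C_\ell$-free graph. Colour its vertices by the vertices of $T$, and call an embedding $\phi$ of $T$ \emph{proper} if $\phi(v)$ has colour $v$ for every $v$. A random colouring shows that we may assume that at least a $v(T)^{-v(T)}$ fraction of all embeddings are proper.

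\begin{claim}\label{clm:path}
If two proper embeddings agree at both ends of a path of $T_0$ of length at most $m$, then they agree on the whole path. If they agree on an edge of $T_0$, then they agree on its clique.
\end{claim}

\begin{proof}
Suppose that $\phi$ and $\phi'$ violate the first assertion. After passing to a subpath, of length $j\ge2$, they differ at every internal vertex. The two images form a cycle of length $2j$, where $4\le2j\le\ell$. The clique of the first edge has $\ell-3$ new vertices, and their colours do not occur on this cycle. Inserting the images under $\phi$ of $\ell-2j$ of them gives a copy of $C_\ell$.

Suppose next that $\phi$ and $\phi'$ agree on an edge $uv$ but differ at a vertex $z$ of its clique. The image under $\phi$ of a Hamilton $u$--$v$ path of the clique forms a copy of $C_\ell$ with $\phi'(z)$.
\end{proof}

Fix the images of the $f$ leaves, which can be done in at most $n^f$ ways, and consider the proper embeddings with these images. Since $m\ge2$, Claim~\ref{clm:path} shows that every hub has a fixed image. We apply the claim to three further kinds of paths.

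An outer vertex is within distance $m-s+1\le m$ of its own hub and of the hub of any adjacent outer vertex. Hence it determines its leg and its outer neighbours. Consequently the outer vertices labelled $x$ all determine each other. A centre is at distance $m$ from the hub of each of its ports, so it determines these ports and the inner vertices of its arms. Finally, two ports of one centre are at distance $2s\le m$, so together they determine the centre.

It follows that the vector $(\phi(x))_{x\in U}$ determines $\phi$. Moreover, the first two entries of each triple determine two ports, then the centre, and then the third entry. These vectors therefore form an $n$-code.
\end{proof}

\subsection{The lower bound}

Let $\cC$ be an $n$-code of maximum size. We define a graph $G_0$ whose vertices lie over the vertices of $T_0$. Over a vertex labelled $x$, put one vertex for each value of the coordinate $x$. Put one vertex over each hub and $n$ vertices over each leaf. A vector in $\cC$, together with one vertex over each leaf, selects one vertex over every vertex of $T_0$, and hence a copy of $T_0$. Let $G_0$ be the union of these $n^f|\cC|$ copies.

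For an edge $vv'$ of $T_0$, a vertex over $v$ has only one neighbour over $v'$, except possibly in two cases:
\begin{enumerate}[label=(E\arabic*),leftmargin=2.9em]
\item $v$ is a hub;
\item $v$ is a port whose label is not the top of its triple, and $v'$ is inner.
\end{enumerate}
In particular, at most $n$ edges lie over each edge of $T_0$.

\begin{lemma}\label{lem:girth}
The graph $G_0$ has no cycle of length at most $\ell$.
\end{lemma}

\begin{proof}
Suppose that $C$ is such a cycle. Since $T_0$ has no cycle of length at most $\ell$, the image of $C$ in $T_0$ is a tree $R$. Each edge of $R$ is traversed at least twice, so $R$ has at most $m$ edges. At a leaf $v$ of $R$, with neighbour $v'$ in $R$, some vertex of $C$ over $v$ has two neighbours over $v'$. Hence (E1) or (E2) holds.

Two hubs are at distance at least $2(m-s)+1>m$. A path which leaves a port through its inner neighbour needs $2s$ steps to reach another outer vertex. It therefore needs at least $2s+(m-s)>m$ steps to reach a hub, and at least $\ell$ steps to reach a port of another centre. Thus all leaves of $R$ are ports of one centre, and none is labelled by the top. A projection has only one such port. So the centre belongs to a pairing $z=(x,y)$, and $R$ is the path of length $2s$ between its ports labelled $x$ and $y$.

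The cycle $C$ can turn back only at the ends of $R$. Hence it consists of an even number of paths of length $2s$, each specified by one value of $z$. If there were only two, they would have the same ends. They would then have the same values of $x$ and $y$, and so the same value of $z$, which is impossible. Therefore $C$ has length at least $8s>\ell$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:graph}]
Obtain $G$ from $G_0$ by extending every edge to its own copy of $K_{\ell-1}$. Then $G$ has $O(n)$ vertices and admits at least $n^fc(n,\cN)$ embeddings of $T$. A cycle inside one clique has length at most $\ell-1$. Any other cycle of $G$ shortens to a cycle of $G_0$, so it is longer than $\ell$ by Lemma~\ref{lem:girth}. Thus $G$ is $C_\ell$-free. Together with Lemma~\ref{lem:upper}, this proves the first assertion.

If $\ell=4$, then $m=2$, and the first part of Claim~\ref{clm:path} holds without the cliques. We may therefore use $T_0$ and $G_0$ in place of $T$ and $G$. All arms have even length, so $T_0$ is bipartite.
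\end{proof}

\section{From entropy inequalities to networks}\label{sec:entropy}

Let $V$ be a finite nonempty set. A \emph{dependency} is an expression $S\to v$ with $\emp\ne S\subseteq V$ and $v\in V$. A \emph{model} of a set $\cD$ of dependencies is a random vector $X=(X_v)_{v\in V}$ in which $X_v$ is a function of $X_S=(X_u)_{u\in S}$ for every $S\to v$ in $\cD$. An \emph{entropy form} is an expression $\psi(X)=\sum_{S\subseteq V}c_SH(X_S)$ with rational coefficients. Put
\[
\mu(\cD,\psi)=\sup\frac{\psi(X)}{H(X)},
\]
where the supremum is over all models with $H(X)>0$.

\begin{theorem}\label{thm:entropy}
From $\cD$ and $\psi$ one can construct a connected network whose capacity exists and belongs to $\mu(\cD,\psi)+\Z$.
\end{theorem}

\begin{proof}
Rewrite each term with $c_S>0$ using $H(X_S)=H(X)-H(X\mid X_S)$. After adding and subtracting a positive multiple of $H(X)$, and allowing repeated terms, we have
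\[
\psi(X)=aH(X)-\frac1M\sum_{j=1}^JH(X_{A_j}\mid X_{B_j})
\]
with integers $a$ and $M,J\ge1$ and sets $A_j,B_j\subseteq V$. Thus $\mu(\cD,\psi)=a-\nu/M$, where
\[
\nu=\inf_X\frac{\sum_jH(X_{A_j}\mid X_{B_j})}{H(X)}\in[0,J].
\]
Put $Q=JM$. We first construct a network $\cN_1$ of capacity $1+J-\nu/Q$.

Add to $V$ new elements $d_{j,i}$ for $j\in[J]$ and $i\in[Q]$, and call the resulting set $V^+$. Add to $\cD$ the dependencies
\begin{equation}\label{eq:digits}
V\to d_{j,i},\qquad B_j\cup\{d_{j,1},\ldots,d_{j,Q}\}\to v\quad(v\in A_j).
\end{equation}
The network $\cN_1$ has a variable $\langle S\rangle$ for each nonempty $S\subseteq V^+$, and we identify $v$ with $\langle\{v\}\rangle$. Its rules are the pairings $\langle S\cup S'\rangle=(\langle S\rangle,\langle S'\rangle)$ for disjoint $S,S'$, and the projections $\langle S\rangle\to v$ for all dependencies $S\to v$ with $v\notin S$. Finally, add variables $\rho_j$ and $z_{j,i}$ with the pairings $z_{j,i}=(d_{j,i},\rho_j)$. This network is connected.

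For the upper bound, choose a vector uniformly from an $n$-code $\cC$. Its coordinates in $V$ form a model $X$, and $H(X)=H(\langle V\rangle)\le\log n$. The whole vector is determined by $X$ and the $\rho_j$. For every $i$,
\[
H(\rho_j\mid X)\le H(\rho_j\mid d_{j,i})=H(z_{j,i})-H(d_{j,i})\le\log n-H(d_{j,i}).
\]
By \eqref{eq:digits}, we have $\sum_iH(d_{j,i})\ge H(X_{A_j}\mid X_{B_j})$. Averaging over $i$ and using $\nu\le Q$ gives
\[
\log|\cC|\le H(X)+J\log n-\frac\nu QH(X)\le\Bigl(1+J-\frac\nu Q\Bigr)\log n.
\]

For the lower bound, fix a model $X$ with $H(X)>0$. For large $N$, prescribe a frequency for each value in the support of $X$, so that the frequencies sum to $N$ and their proportions tend to the distribution of $X$. Let $\cB$ be the set of sequences of length $N$ with these frequencies. Regard its members as vectors indexed by $V$. They satisfy $\cD$. By Stirling's formula, the projection $\cB_S$ of $\cB$ to $S$ has size $2^{NH(X_S)+o(N)}$. Choose $N=(1+o(1))\log n/H(X)$ so that $|\cB|\le n$.

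Permutations of the $N$ positions act transitively on $\cB$. Hence all fibres of $\cB_{A_j\cup B_j}\to\cB_{B_j}$ have the same size $F_j$. Put $m_j=\lceil F_j^{1/Q}\rceil$. Number the members of each fibre by distinct elements of $[m_j]^Q$, and let $d_{j,1},\ldots,d_{j,Q}$ be the digits of this number. Then \eqref{eq:digits} holds. Let $\langle S\rangle$ be the tuple of coordinates in $S$, let the $\rho_j$ range freely over $[\lfloor n/m_j\rfloor]$, and let $z_{j,i}$ be the corresponding pair. We obtain an $n$-code of size $|\cB|\prod_j\lfloor n/m_j\rfloor$, which has exponent
\[
1+J-\frac{\sum_jH(X_{A_j}\mid X_{B_j})}{QH(X)}.
\]
Taking the supremum over $X$ shows that $\cN_1$ has the claimed capacity.

Now take $J$ disjoint copies of $\cN_1$. Add one variable $o$, and a projection $x\to o$ from one variable of each copy. The new network $\cN$ is connected. Since $o$ is determined by the other variables and may be constant, $c(n,\cN)=c(n,\cN_1)^J$. Its capacity is $J(1+J)-\nu/M\in\mu(\cD,\psi)+\Z$.
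\end{proof}

\section{From infinite linear programs to entropy inequalities}\label{sec:programs}

This section contains the main step. We define a class of infinite linear programs, and show that the value of each stable program is the best constant in an entropy inequality with finitely many variables.

\subsection{Word programs}

A \emph{word program} consists of a finite alphabet $\Sigma$, unknown functions $w_1,\ldots,w_p$ on $\Sigma^*$, finitely many constraints and an objective. Each constraint has the form
\[
\sum_jc_j\,w_{i_j}(\sigma u_j)\ge0\qquad\text{for all }\sigma\in\Sigma^*,
\]
where the sum is finite, $c_j\in\Z$ and $u_j\in\Sigma^*$. An equation stands for two constraints. The objective $\Psi(w)$ is a rational linear combination of finitely many values $w_i(u)$.

For $\eps\ge0$, call $w=(w_1,\ldots,w_p)$ \emph{$\eps$-feasible} if the $w_i$ are nonnegative and bounded, and the left side of every constraint is at least $-(|\sigma|+1)\eps$ for every $\sigma$. The program has \emph{stable value} $\xi$ if the following hold.
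\begin{enumerate}[label=(V\arabic*),leftmargin=2.9em]
\item There is a constant $C$ such that $\Psi(w)\le\xi w_1(\emp)+C\eps$ for every $\eps\ge0$ and every $\eps$-feasible $w$.
\item There is a $0$-feasible $w$ with $w_1(\emp)=1$, $\Psi(w)=\xi$ and $\sum_{i,\sigma}(|\sigma|+1)w_i(\sigma)<\infty$.
\end{enumerate}

\begin{theorem}\label{thm:program}
If a word program has stable value $\xi$, then there are $\cD$ and $\psi$ with $\mu(\cD,\psi)\in\xi+\Z$. They can be computed from the program and integer upper bounds for $|\xi|$, the constant in \textup{(V1)} and the sum in \textup{(V2)}.
\end{theorem}

We first normalize the program. Adding an integer multiple of $w_1(\emp)$ to the objective, we may assume that $\xi\ge0$. Replace every term of a constraint, counted with multiplicity, and every term of the objective by a new unknown. Tie each new unknown to the term it replaces by a finite chain of equations $w'(\sigma)=w''(\sigma u)$ with $|u|\le1$, using further new unknowns. An $\eps$-feasible solution of the new program restricts to an $O(\eps)$-feasible solution of the old one, and the objectives differ by $O(\eps)$. The solution in (V2) extends to the new program. Thus the stable value is unchanged, and all constants change by computable amounts.

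We may therefore assume that $\Psi(w)=\sum_i\psi_iw_i(\emp)$ and that each constraint $e$ reads
\begin{equation}\label{eq:normal}
\sum_{i\in Q_e}w_i(\sigma u_i)\le\sum_{i\in P_e}w_i(\sigma u_i),
\end{equation}
where $P_e$ and $Q_e$ are disjoint subsets of $[p]$. The words $u_i$ depend on $e$ and have length at most one. Fix an integer $L$ which is at least twice the sum in (V2).

\subsection{The variables and dependencies}

Let $\Gamma=\Sigma\cup\{\diamond\}$, where $\diamond$ is a new letter. We use the same symbol for an element of $V$ and its random variable. For $i\in[p]$, $g\in\Gamma$, each constraint $e$ and $2\le j\le L$, the set $V$ contains
\begin{itemize}[leftmargin=2em]
\item the \emph{states} $Y_i$ and $Z_e$, and the \emph{outputs} $y_i$, $y_{i,g}$ and $z_e$;
\item the \emph{primed variables} $Y_i'$, $Z_e'$ and $y_i'$;
\item the variables $W_g$, $D$, $R_j$ and $S_j$.
\end{itemize}
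Put $y_{i,\emp}=y_i$. Let $\bA$ be the tuple of all states and outputs, and let $\bA'$ be the tuple of primed variables. The set $\cD$ consists of the following dependencies.
\begin{enumerate}[label=(D\arabic*),leftmargin=2.9em]
\item $Y_i$ determines $y_i$ and every $y_{i,g}$, and $Z_e$ determines $z_e$.
\item $z_e$ and $(y_{i,u_i})_{i\in P_e}$ together determine $(y_{i,u_i})_{i\in Q_e}$.
\item For each state $A$ and each $g$, the pair $(A,W_g)$ determines $A'$, and $(A',D)$ determines $A$.
\item Given $W_g$, the variables $y_{i,g}$ and $y_i'$ determine each other. Given $D$, the variables $y_i'$ and $y_i$ determine each other.
\item $(R_j,S_j)$ determines $y_{1,\diamond}$.
\end{enumerate}
For a model $X$, define the two entropy forms $\Psi(X)=\sum_i\psi_iH(y_{i,\diamond})$ and
\begin{align*}
\eps(X)={}&\sum_{g\in\Gamma}I(\bA;W_g)+I(\bA';D)+\sum_e\Cor\bigl(Z_e,(Y_i)_{i\in Q_e}\bigr)\\
&+\Cor(y_{1,\diamond},R_2,\ldots,R_L)+\sum_{j=2}^LI(y_{1,\diamond};S_j).
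\end{align*}
In $\Cor(Z_e,(Y_i)_{i\in Q_e})$, each $Y_i$ is a separate argument. Every summand of $\eps(X)$ is nonnegative.

\subsection{The resampling estimate}

\begin{lemma}\label{lem:resample}
There is an integer $C'$ such that every model $X$ satisfies $L\Psi(X)-C'\eps(X)\le\xi H(X)$.
\end{lemma}

\begin{proof}
Write $\eps=\eps(X)$. For a word $\tau=g_1\cdots g_k\in\Gamma^*$, define a random sequence as follows. Let $\bA^0$ have the distribution of $\bA$. At step $j$, draw $(W^j,\bA'^{\,j})$ from the conditional distribution of $(W_{g_j},\bA')$ given $\bA=\bA^{j-1}$. Then draw $(D^j,\bA^j)$ from the conditional distribution of $(D,\bA)$ given $\bA'=\bA'^{\,j}$. Use fresh randomness for each draw. By induction, $(\bA^{j-1},W^j,\bA'^{\,j})$ is distributed as $(\bA,W_{g_j},\bA')$, and $(\bA'^{\,j},D^j,\bA^j)$ is distributed as $(\bA',D,\bA)$. Thus (D1)--(D4) hold at every step.

Put $\theta^j=(W^1,D^1,\ldots,W^j,D^j)$. The variable $W^j$ depends on the earlier draws only through $\bA^{j-1}$, and $D^j$ depends on the earlier draws only through $\bA'^{\,j}$. The chain rule gives
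\begin{equation}\label{eq:step}
I(\bA^0,\ldots,\bA^{j-1};W^j,D^j\mid\theta^{j-1})\le I(\bA;W_{g_j})+I(\bA';D)\le\eps.
\end{equation}
Summing over $j$, we obtain
\begin{equation}\label{eq:total}
I(\bA^0;\theta^k)\le k\eps.
\end{equation}

For an output $y$, put $h_\tau(y)=H(y^k\mid\theta^k)$. The sequence for $\tau g$ extends the sequence for $\tau$. By (D4),
\[
h_{\tau g}(y_i)=H(y_i^{k+1}\mid\theta^{k+1})=H(y_i'^{\,k+1}\mid\theta^{k+1})=H(y_{i,g}^k\mid\theta^{k+1}).
\]
Hence \eqref{eq:step} gives
\begin{equation}\label{eq:shift}
|h_{\tau g}(y_i)-h_\tau(y_{i,g})|\le\eps.
\end{equation}

Fix a constraint $e$. By (D3), each state at time $k$ is a function of the same state at time $0$ and of $\theta^k$. By (D1), the same holds for its outputs. Lemma~\ref{lem:cor} and \eqref{eq:total} therefore give
\[
\Cor\bigl(z_e^k,(y_{i,u_i}^k)_{i\in Q_e}\mid\theta^k\bigr)\le(k+1)\eps.
\]
On the other hand, (D2) gives
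\[
H\bigl(z_e^k,(y_{i,u_i}^k)_{i\in Q_e}\mid\theta^k\bigr)\le h_\tau(z_e)+\sum_{i\in P_e}h_\tau(y_{i,u_i}).
\]
Adding these two inequalities and cancelling $h_\tau(z_e)$, we get
\begin{equation}\label{eq:compare}
\sum_{i\in Q_e}h_\tau(y_{i,u_i})\le\sum_{i\in P_e}h_\tau(y_{i,u_i})+(|\tau|+1)\eps.
\end{equation}

Now put $w_i(\sigma)=h_{\diamond\sigma}(y_i)$ for $\sigma\in\Sigma^*$. These functions take values in $[0,H(X)]$. By \eqref{eq:shift} and \eqref{eq:compare}, they satisfy \eqref{eq:normal} with error at most $(|\sigma|+2+p)\eps$. So $w$ is $(p+2)\eps$-feasible. Also $|w_i(\emp)-H(y_{i,\diamond})|\le\eps$, by \eqref{eq:shift} with $\tau=\emp$. Condition (V1) yields
\[
\Psi(X)\le\xi H(y_{1,\diamond})+C''\eps,\qquad C''=(p+2)C+\xi+\sum_i|\psi_i|.
\]
Finally, (D5) gives $H(y_{1,\diamond})\le H(R_j)+I(y_{1,\diamond};S_j)$ for every $j$. Therefore
\[
LH(y_{1,\diamond})\le H(y_{1,\diamond})+\sum_{j=2}^L\bigl(H(R_j)+I(y_{1,\diamond};S_j)\bigr)\le H(X)+\eps.
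\]
Since $\xi\ge0$, any integer $C'\ge LC''+\xi$ has the required property.
\end{proof}

\subsection{The extremal models}

\begin{lemma}\label{lem:models}
For every positive integer $N$ there is a model $X_N$ such that, as $N\to\infty$,
\[
H(X_N)=LN,\qquad\Psi(X_N)=\xi N+O(1),\qquad\eps(X_N)=o(N).
\]
\end{lemma}

\begin{proof}
Let $w$ be the solution in (V2). A \emph{track} with word $\sigma=g_1\cdots g_k\in\Sigma^*$ is a sequence of bits $(b_0,\ldots,b_k)$. For each $i$ and $\sigma$, take $\lfloor Nw_i(\sigma)\rfloor$ tracks with word $\sigma$ and \emph{index} $i$. The total number of bits is at most $LN/2$. Let $E$ be the $\mathbb F_2$-space of all assignments to these bits.

For $g\in\Gamma$, define a linear map $\Theta_g:E\to E$ on each track separately. If $g\in\Sigma$, then the new bit in position $j\ge1$ is $b_{j-1}$ when $g_j=g$, and all other new bits are zero. The map $\Theta_\diamond$ keeps $b_0$ and sets the other bits to zero. To \emph{cut} a track with word $\sigma u$ to $\sigma$ is to keep its first $|\sigma|+1$ bits. Cutting commutes with every $\Theta_g$.

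We next define the states and outputs as linear functions of $\bx\in E$. Let $Y_i(\bx)$ list the tracks of index $i$, let $y_i(\bx)$ list their last bits, and put $y_{i,g}(\bx)=y_i(\Theta_g\bx)$. Apart from zero entries, $y_{i,g}$ lists the bits $b_{|\sigma|}$ of the tracks of index $i$ with a word of the form $\sigma g$ when $g\in\Sigma$. Similarly, $y_{i,\diamond}$ lists the bits of the tracks of index $i$ with the empty word.

Fix a constraint $e$ and a word $\sigma$. For $i\in P_e\cup Q_e$, cut to $\sigma$ all tracks of index $i$ with word $\sigma u_i$. Call them $P$-tracks or $Q$-tracks according to their index. Match as many $Q$-tracks as possible to distinct $P$-tracks. By \eqref{eq:normal}, the number of unmatched $Q$-tracks is at most
\begin{equation}\label{eq:unmatched}
\sum_{i\in P_e}\bigl(Nw_i(\sigma u_i)-\lfloor Nw_i(\sigma u_i)\rfloor\bigr)\le\sum_{i\in P_e}\min\{1,Nw_i(\sigma u_i)\}.
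\end{equation}
Let $Z_e(\bx)$ list, over all $\sigma$, the sum of each matched $Q$-track and its partner, and also each unmatched $Q$-track. Let $z_e(\bx)$ list the last bits of these sequences. Then (D1) and (D2) hold. Moreover, for every state $A$ and every $g$, the value $A(\bx)$ determines $A(\Theta_g\bx)$.

Choose $\bx,\bx'\in E$ independently and uniformly. Evaluate the states and outputs at $\bx$, and define the primed variables by evaluating the same functions at $\bx'$. Put
\[
W_g=\bx'+\Theta_g\bx,\qquad D=\bx+\bx'.
\]
For every linear function $A$, we have $A(\bx')=A(\Theta_g\bx)+A(W_g)$ and $A(\bx)=A(\bx')+A(D)$. This proves (D3) and (D4). Since $W_g$ is independent of $\bx$ and $D$ is independent of $\bx'$, we also have $I(\bA;W_g)=I(\bA';D)=0$.

Add independent uniform bits to those of $\bx$ and $\bx'$, so that there are exactly $LN$ bits. The output $y_{1,\diamond}$ lists exactly $N$ of them. Divide the remaining bits into blocks $R_2,\ldots,R_L$ of size $N$, and put $S_j=R_j+y_{1,\diamond}$. Then (D5) holds, the last two terms of $\eps(X_N)$ vanish, and $H(X_N)=LN$. Furthermore, $H(y_{i,\diamond})=\lfloor Nw_i(\emp)\rfloor$, so $\Psi(X_N)=\xi N+O(1)$.

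It remains to bound $\Cor(Z_e,(Y_i)_{i\in Q_e})$. The $Y_i$ are independent, and $P_e$ is disjoint from $Q_e$. Hence the matched sums are independent of $(Y_i)_{i\in Q_e}$, and the correlation equals the number of bits in the unmatched $Q$-tracks. By \eqref{eq:unmatched}, this number is at most
\[
N\sum_{\sigma}(|\sigma|+1)\sum_{i\in P_e}\min\{1/N,w_i(\sigma u_i)\}.
\]
This is $o(N)$ by (V2) and dominated convergence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:program}]
Put $\psi(X)=L\Psi(X)-C'\eps(X)$. Lemma~\ref{lem:resample} gives $\mu(\cD,\psi)\le\xi$, and Lemma~\ref{lem:models} gives $\mu(\cD,\psi)\ge\xi$. The integers $L$ and $C'$ are computable from the stated data.
\end{proof}

\section{Completion of the main theorems}\label{sec:completion}

By Theorems~\ref{thm:program}, \ref{thm:entropy} and~\ref{thm:graph}, every stable value is, up to an integer, both the capacity of a connected network and the exponent of some $\ex(n,T,C_\ell)$. It remains to choose the programs.

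\subsection{Algebraic values}

\begin{lemma}\label{lem:algebraic}
Every real algebraic number $\xi$ is the stable value of a word program.
\end{lemma}

\begin{proof}
Take $\beta$ from Lemma~\ref{lem:pisot} and put $\lambda=1/\beta$. Let $P(z)=\sum_ja_jz^j\in\Z[z]$ be a minimal polynomial of $\lambda$. Then $\lambda$ is a simple root of $P$, and it is the only root in the closed unit disc. Write $\xi=R(\lambda)$ with $R(z)=\sum_jr_jz^j\in\Q[z]$.

Use an alphabet with one letter, and identify words with their lengths. The program has one unknown $w$, the equation $\sum_ja_jw(i+j)=0$ for all $i\ge0$, and the objective $\Psi(w)=\sum_jr_jw(j)$. The function $w(i)=\lambda^i$ satisfies (V2).

The function $(R(z)-\xi)/P(z)$ is holomorphic in a neighbourhood of the closed unit disc. Hence its Taylor coefficients $b_i$ decay exponentially. If $w$ is $\eps$-feasible, then it is bounded, and comparing coefficients gives
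\[
\Psi(w)-\xi w(0)=\sum_{i\ge0}b_i\sum_ja_jw(i+j)\le\eps\sum_{i\ge0}(i+1)|b_i|.
\]
This proves (V1).
\end{proof}

\subsection{Values defined by matrix products}

Call $F:\Sigma^*\to\Z$ \emph{recognizable} if
\[
F(g_1\cdots g_k)=\mathbf a\,M_{g_1}\cdots M_{g_k}\mathbf b,
\]
where $\mathbf a$ is a nonnegative integer row vector, the $M_g$ are nonnegative integer square matrices, and $\mathbf b$ is an integer column vector. Direct sums and Kronecker products show that sums, differences and pointwise products of recognizable functions are recognizable. We may assume that $\mathbf a=(1,0,\ldots,0)$, after replacing $M_g$ and $\mathbf b$ by
\[
\begin{pmatrix}0&\mathbf aM_g\\0&M_g\end{pmatrix}\qquad\text{and}\qquad\begin{pmatrix}\mathbf a\mathbf b\\\mathbf b\end{pmatrix}.
\]

\begin{lemma}\label{lem:matrix}
Let $F$ be recognizable, with $\mathbf a=(1,0,\ldots,0)$. Let $\Lambda\ge1$ be an integer bounding all row sums of the $M_g$, and put $B=2|\Sigma|\Lambda$ and
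\[
\eta(F)=\sum_{\sigma\in\Sigma^*}B^{-2|\sigma|}\max\{F(\sigma),0\}.
\]
Then $-\eta(F)$ is the stable value of a word program. The program and the bounds required in Theorem~\ref{thm:program} are computable from the matrices and $\mathbf b$.
\end{lemma}

\begin{proof}
Let the matrices have order $p$, and put $b=\|\mathbf b\|_\infty$. The unknowns are the entries of a row vector $\bw=(w_1,\ldots,w_p)$ and one further function $t$. The constraints are
\[
B\bw(\sigma g)=\bw(\sigma)M_g\quad(g\in\Sigma),\qquad
Bt(\sigma)\ge\sum_gt(\sigma g),\qquad
Bt(\sigma)\ge\sum_gt(\sigma g)+B\bw(\sigma)\mathbf b.
\]
The objective is $\Psi=-t(\emp)-2b\delta$, where $\delta=\sum_{i\ge2}w_i(\emp)$. We shall use $\sum_{|\sigma|=k}B^{-|\sigma|}\le2^{-k}$.

For $\sigma=g_1\cdots g_k$, put
\[
\bw^*(\sigma)=B^{-k}\mathbf aM_{g_1}\cdots M_{g_k},\qquad
t^*(\sigma)=\sum_{\tau\in\Sigma^*}B^{-|\tau|}\max\{\bw^*(\sigma\tau)\mathbf b,0\}.
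\]
This solution is $0$-feasible, and its objective is $-\eta(F)$. Since $\|\bw^*(\sigma)\|_1\le(2|\Sigma|)^{-k}$ and $t^*(\sigma)\le2b(2|\Sigma|)^{-k}$, we have $\eta(F)\le2b$, and the sum in (V2) is at most $4+8b$.

Now let $(\bw,t)$ be $\eps$-feasible. Induction on $|\sigma|$ gives
\[
\|\bw(\sigma)-w_1(\emp)\bw^*(\sigma)\|_1\le\delta+p|\sigma|^2\eps.
\]
The last two constraints give
\[
t(\sigma)\ge\frac1B\sum_gt(\sigma g)+\max\{\bw(\sigma)\mathbf b,0\}-(|\sigma|+1)\eps.
\]
Iterating from the empty word and using $t\ge0$, we obtain
\[
t(\emp)\ge\eta(F)w_1(\emp)-\sum_{k\ge0}2^{-k}\bigl(b\delta+(bpk^2+k+1)\eps\bigr)
=\eta(F)w_1(\emp)-2b\delta-(6bp+4)\eps.
\]
Thus (V1) holds with $C=6bp+4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part~(i) follows from Lemma~\ref{lem:algebraic} and the three reductions.

For part~(ii), let $\Sigma=\{0,1\}$, and let $|\sigma|_g$ be the number of letters $g$ in $\sigma$. Constants and the functions $3^{|\sigma|_0}$ and $|\sigma|_1$ are recognizable. Hence so is
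\[
F(\sigma)=1-\bigl(3^{|\sigma|_0}-|\sigma|_1\bigr)^2.
\]
The function $\max\{F,0\}$ is the indicator of the words with $|\sigma|_1=3^{|\sigma|_0}$. With $k_i=i+3^i$, we get
\[
\eta(F)=\sum_{i\ge0}\binom{k_i}{i}B^{-2k_i}.
\]
The partial sum up to $i$ is a fraction with denominator $q_i=B^{2k_i}$. Since $\binom{k_i}{i}\le k_i^{\,i}=B^{o(k_i)}$, the remaining sum is positive and equals $q_i^{-3+o(1)}$. By Lemma~\ref{lem:roth}, the number $\eta(F)$ is transcendental. Lemma~\ref{lem:matrix} and the three reductions now prove part~(ii). The assertion for $\ell=4$ is contained in Theorem~\ref{thm:graph}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:undecidable}]
Take an instance of the problem in Lemma~\ref{lem:post}. For $\sigma=g_1\cdots g_k$, let $F_u(\sigma)$ be the integer whose digits in base three are $u_{g_1}\cdots u_{g_k}$. It is recognizable, because
\[
\bigl(1,F_u(\sigma g)\bigr)=\bigl(1,F_u(\sigma)\bigr)\begin{pmatrix}1&F_u(g)\\0&3^{|u_g|}\end{pmatrix}.
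\]
Define $F_v$ in the same way. The digits are $1$ and $2$, so $F_u(\sigma)=F_v(\sigma)$ exactly when the two concatenations are equal. Put
\[
F(\sigma)=1-\mathbf 1_{\{\sigma=\emp\}}-\bigl(F_u(\sigma)-F_v(\sigma)\bigr)^2.
\]
Then $F$ is recognizable, and $\max\{F,0\}$ is the indicator of the nonempty solutions. Hence $0\le\eta(F)\le\sum_{k\ge1}4^{-k}<1$, and $\eta(F)=0$ if and only if the instance has no solution.

Lemma~\ref{lem:matrix} and the three reductions compute a connected graph $T$ for which $\ex(n,T,C_\ell)$ has an exponent in $-\eta(F)+\Z$. This exponent is an integer if and only if the instance has no solution. The theorem follows from Lemma~\ref{lem:post}.
\end{proof}

\section{Forbidden hypergraphs}\label{sec:hyper}

The last step is to realize networks as ordinary Tur\'an problems.

\begin{lemma}\label{lem:hyper}
From a network $\cN$ with $k$ variables one can construct a finite family $\cF$ of $k$-uniform hypergraphs such that
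\[
\ex_k(n,\cF)\le k^kc(n,\cN)\qquad\text{and}\qquad\ex_k(kn,\cF)\ge c(n,\cN).
\]
\end{lemma}

\begin{proof}
Call $S\subseteq U$ \emph{closed} if $x\in S$ implies $z\in S$ for each projection $x\to z$, and $z\in S$ is equivalent to $\{x,y\}\subseteq S$ for each pairing $z=(x,y)$. A subset of $[n]^U$ is a code exactly when any two of its vectors agree on a closed set of coordinates.

Call an edge $A$ of a $k$-uniform hypergraph \emph{good} if there is a bijection $\pi_A:A\to U$ such that $\pi_A(A\cap A')$ is closed for every edge $A'$. This depends only on which subsets of $A$ occur as intersections. Let $\cF$ be the family of $k$-uniform hypergraphs with at most $2^k$ edges and no isolated vertex in which some edge is not good. Then a hypergraph is $\cF$-free exactly when all its edges are good.

An $n$-code is a $k$-partite hypergraph on $U\times[n]$ whose edges are all good. This proves the second inequality. For the first, take an $n$-vertex $\cF$-free hypergraph and fix $\pi_A$ for each edge. Colour the vertices randomly by $U$, and keep an edge $A$ if the colouring agrees with $\pi_A$ on $A$. Each edge is kept with probability $k^{-k}$, and the kept edges, read as vectors indexed by $U$, form an $n$-code.
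\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hyper}]
By Lemma~\ref{lem:hyper}, the exponent of $\ex_k(n,\cF)$ equals the capacity of $\cN$. Apply this to the networks obtained from the programs of Section~\ref{sec:completion} through Theorems~\ref{thm:program} and~\ref{thm:entropy}.
\end{proof}

\begin{thebibliography}{99}
\small
\setlength{\itemsep}{0pt}

\bibitem{AS} N.~Alon and C.~Shikhelman, Many $T$ copies in $H$-free graphs, \emph{J. Combin. Theory Ser. B} 121 (2016), 146--172.

\bibitem{Austin} T.~Austin, Rational group ring elements with kernels having irrational dimension, \emph{Proc. Lond. Math. Soc.} 107 (2013), 1424--1448.

\bibitem{BC} B.~Bukh and D.~Conlon, Rational exponents in extremal graph theory, \emph{J. Eur. Math. Soc.} 20 (2018), 1747--1757.

\bibitem{CY} T.~H.~Chan and R.~W.~Yeung, On a relation between information inequalities and group theory, \emph{IEEE Trans. Inform. Theory} 48 (2002), 1992--1995.

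\bibitem{CGZZ} Q.~Cui, E.~Gy\H{o}ri, C.~Zhang and X.~Zhu, The maximum number of triangles in a graph without pentagons, arXiv:2611.33685.

\bibitem{EHK} S.~English, A.~Halfpap and R.~A.~Krueger, Rational exponents for cliques, preprint, 2024.

\bibitem{ES} S.~English and S.~Spiro, Rational exponents for general graphs, preprint, 2025.

\bibitem{Erdos} P.~Erd\H{o}s, On the combinatorial problems which I would most like to see solved, \emph{Combinatorica} 1 (1981), 25--42.

\bibitem{EG} P.~Erd\H{o}s and T.~Gallai, On maximal paths and circuits of graphs, \emph{Acta Math. Acad. Sci. Hungar.} 10 (1959), 337--356.

\bibitem{Frankl} P.~Frankl, All rationals occur as exponents, \emph{J. Combin. Theory Ser. A} 42 (1986), 200--206.

\bibitem{GGMV} D.~Gerbner, E.~Gy\H{o}ri, A.~Methuku and M.~Vizer, Generalized Tur\'an problems for even cycles, \emph{J. Combin. Theory Ser. B} 145 (2020), 169--213.

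\bibitem{GS} L.~Gishboliner and A.~Shapira, A generalized Tur\'an problem and its applications, \emph{Int. Math. Res. Not.} (2020), 3417--3452.

\bibitem{GT} T.~Gogacz and S.~Toru\'nczyk, Entropy bounds for conjunctive queries with functional dependencies, in \emph{Proc. 20th International Conference on Database Theory}, 2017.

\bibitem{GLVV} G.~Gottlob, S.~T.~Lee, G.~Valiant and P.~Valiant, Size and treewidth bounds for conjunctive queries, \emph{J. ACM} 59 (2012), Article 16.

\bibitem{Grabowski} \L.~Grabowski, On Turing dynamical systems and the Atiyah problem, \emph{Invent. Math.} 198 (2014), 27--69.

\bibitem{HC} Z.~Han and Y.~Chen, Counting shorter even cycles in graphs forbidding an even cycle, arXiv:2611.24238.

\bibitem{KY} L.~K\"uhne and G.~Yashfe, On entropic and almost multilinear representability of matroids, preprint, 2022.

\bibitem{Letzter} S.~Letzter, Many $H$-copies in graphs with a forbidden tree, \emph{SIAM J. Discrete Math.} 33 (2019), 2360--2368.

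\bibitem{Li} C.~T.~Li, Undecidability of network coding, conditional information inequalities, and conditional independence implication, \emph{IEEE Trans. Inform. Theory} 69 (2023), 3493--3510.

\bibitem{Liu} C.-H.~Liu, Homomorphism counts in robustly sparse graphs, preprint, 2021.

\bibitem{LW} Z.~Liu and C.~Wu, Generalized Tur\'an problems for shorter even cycles, arXiv:2609.37376.

\bibitem{Luo} R.~Luo, The maximum number of cliques in graphs without long cycles, \emph{J. Combin. Theory Ser. B} 128 (2018), 219--226.

\bibitem{Matus} F.~Mat\'u\v{s}, Infinitely many information inequalities, in \emph{Proc. IEEE International Symposium on Information Theory}, 2007, 41--44.

\bibitem{Paz} A.~Paz, \emph{Introduction to Probabilistic Automata}, Academic Press, 1971.

\bibitem{Post} E.~L.~Post, A variant of a recursively unsolvable problem, \emph{Bull. Amer. Math. Soc.} 52 (1946), 264--268.

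\bibitem{Roth} K.~F.~Roth, Rational approximations to algebraic numbers, \emph{Mathematika} 2 (1955), 1--20.

\bibitem{Salem} R.~Salem, \emph{Algebraic Numbers and Fourier Analysis}, Heath, 1963.

\bibitem{Yashfe} G.~Yashfe, On the recognition problem for limits of entropy polymatroids, preprint, 2025.

\bibitem{ZY} Z.~Zhang and R.~W.~Yeung, On characterization of entropy function via information inequalities, \emph{IEEE Trans. Inform. Theory} 44 (1998), 1440--1452.

\bibitem{ZW} X.~Zhao and Y.~Wang, Counting cycles in graphs with bounded circumference, arXiv:2607.10779.

\bibitem{Zhu} X.~Zhu, E.~Gy\H{o}ri, Z.~He, Z.~Lv, N.~Salia and C.~Xiao, Stability version of Dirac's theorem and its applications for generalized Tur\'an problems, \emph{Bull. Lond. Math. Soc.} 55 (2023), 1857--1873.

\end{thebibliography}

\end{document}
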